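\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Spin}{Spin}
\newcommand{\F}{\mathbb F}
\newcommand{\CL}{\mathcal C}
\newcommand{\SCL}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\gb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}
\title[Representations of classical groups]{Representations of finite classical groups which are irreducible over subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

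\begin{abstract}
Let $G$ be a symplectic, unitary or spin group of dimension at least $70$ over $\F_q$, where $q\geq 11$. In every non-defining characteristic we determine the representations of $G$ which are irreducible over a maximal subgroup. The one exception is the stabilizer of a maximal totally singular subspace, for which we prove that the representation has rank at most $4$. This exception does not affect the resulting theorem on quasi-simple subgroups. For spin groups, the answer is periodic in the dimension with period $4$.
\end{abstract}

\maketitle

\section{Introduction}
The main open part of the Aschbacher--Scott program \cite{A,AS} concerns the maximal subgroups of finite classical groups. Such a subgroup lies in one of the geometric collections $\CL_1,\dots,\CL_8$, which are understood \cite{KL}, or in the collection $\SCL$ of absolutely irreducible almost quasi-simple groups. To decide whether a member of $\SCL$ is maximal, one needs to know its overgroups in $\SCL$. This leads to the following question \cite[Problem 1.1]{KST}, in which $\F$ is an algebraically closed field of characteristic $\ell\geq0$.

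\begin{Problem}\label{restr}
Given an almost quasi-simple group $G$, find the $\F G$-modules $V$ with $\dim V>1$ and the proper subgroups $X$ for which $\Res^G_XV$ is irreducible.
\end{Problem}

For symmetric and alternating groups and their covers, the problem is now essentially solved; see \cite{Sa,KST,KMT1,KMT2} and the references there. Among the classical groups in non-defining characteristic, Kleshchev and Tiep \cite{KT} settled the linear groups. For the other classical groups, Seitz \cite{Se} listed the possible subgroups $X$ which are of Lie type in the same characteristic as $G$, and some groups of small rank are treated in \cite{SF,ABP}. Seitz's list includes the stabilizers of non-singular vectors in orthogonal groups. As far as we know, the modules for this family have not been determined, even for $\ell=0$.

In this paper we treat the symplectic, unitary and orthogonal groups together. Let $q\geq 11$ be a power of a prime $p\neq\ell$, and let $G$ be $Sp_N(q)$, $SU_N(q)$ or $\Spin_N^{\epsilon}(q)$, with natural module $W$. In the last case $N$ is even if $q$ is even, and then $G=\Omega_N^\epsilon(q)$.

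Two kinds of modules appear in the answer. The first are the \emph{Weil modules} of $Sp_N(q)$ with $q$ odd and of $SU_N(q)$. For $SU_N(q)$ with $N$ even, they come from modules $V_\theta$ labeled by the homomorphisms $\theta:\{\zeta\mid\zeta^{q+1}=1\}\to\F^\times$; see \S5.

The second kind occurs for spin groups. For a singular vector $x\neq0$, the unipotent radical of the stabilizer of $\la x\ra$ is isomorphic to $x^\perp/\la x\ra$, and so is its character group. We call $V$ \emph{quadratic} if only singular vectors (zero included) occur as characters of this group on $V$. Write $W$ as the orthogonal sum of $2k$ hyperbolic planes and a space $W_0$ with $2\leq\dim W_0\leq5$. Define a set $\Sigma$ of irreducible $\F\Spin(W_0)$-modules as follows, with $\Sigma=\emptyset$ in the cases not shown:
$$
\begin{array}{l|l|l}
 & \Spin(W_0) & \Sigma\\ \hline
N\equiv2\ (\bmod\ 4) & \text{cyclic of order }q-\epsilon & \text{the non-trivial characters}\\
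N\equiv0\ (\bmod\ 4),\ \epsilon=+ & SL_2(q)\times SL_2(q) & \tau\boxtimes 1\text{ and }1\boxtimes\tau,\ \tau\neq1\\
N\equiv1\ (\bmod\ 4) & Sp_4(q) & \text{the Weil modules}
\end{array}
$$
In \S7 we attach to each $\sigma\in\Sigma$ an irreducible quadratic $\F G$-module $L(\sigma)$. These modules are pairwise non-isomorphic, and there are at most $k+1$ other irreducible quadratic modules. For a non-singular vector $z\in W$, call $\sigma\in\Sigma$ \emph{$z$-admissible} if one of the following holds:
\begin{itemize}
\item $N\equiv 2\pmod 4$ and $\sigma^2\neq1$;
\item $N\equiv0\pmod 4$;
\item $N\equiv1\pmod 4$ and $z^\perp$ has minus type.
\end{itemize}

Our main result is the following. The \emph{rank} of a module is defined in \S2; the Weil modules are those of rank $1$.

\begin{theorem}\label{main}
Let $q\geq11$ and $N\geq70$. Let $V$ be an irreducible $\F G$-module with $\dim V>1$, and let $M$ be a maximal subgroup of $G$.

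{\rm (A)} Suppose that $M$ is not the stabilizer of a maximal totally singular subspace. Then $\Res^G_MV$ is irreducible if and only if one of the following holds:
\begin{enumerate}
\item[(i)] $G=Sp_N(q)$, $q$ is odd, and $V$ is a Weil module. Either $M=Sp_{N/s}(q^s).s$, or $M=Sp_{N/2}(q)\wr \mathsf S_2$, $\ell\neq2$ and $\dim V=(q^{N/2}-1)/2$.
\item[(ii)] $G=SU_N(q)$, $N$ is even, $M=N_G(Sp_N(q))$, and $V=V_\theta$. Either $\theta^2\neq1$, or $\theta(\zeta)\neq1$ for some $\zeta$ with $\zeta^{N/2}=1$.
\item[(iii)] $G$ is a spin group, $M$ is the stabilizer of a non-singular $1$-space $\la z\ra$, and $V=L(\sigma)$. Either $\sigma$ is $z$-admissible, or $\sigma$ does not factor through $\Omega(W_0)$.
\item[(iv)] $G$ is a spin group, $M$ is the stabilizer of a singular $1$-space, $V$ is quadratic, and $O_p(M)$ fixes no nonzero vector of $V$.
\end{enumerate}

{\rm (B)} If $M$ is the stabilizer of a maximal totally singular subspace and $\Res^G_MV$ is irreducible, then $V$ has rank at most $2$, $3$ or $4$, according as $G$ is symplectic, unitary or orthogonal.
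\end{theorem}

The bounds in (B) are sharp (Remark \ref{sharp}), but we do not list the modules in that case. Since the quasi-simple normal subgroup of a member of $\SCL$ is itself irreducible, containments in $\SCL$ are governed by quasi-simple subgroups. For these, the parabolic cases disappear:

\begin{theorem}\label{quasi}
Let $q\geq11$ and $N\geq72$. Let $X$ be a proper quasi-simple subgroup of $G$, and let $V$ be an $\F G$-module with $\dim V>1$. If $\Res^G_XV$ is irreducible, then one of the following holds:
\begin{enumerate}
\item[(i)] $G=Sp_N(q)$, $q$ is odd, $V$ is a Weil module, and $X\leq Sp_{N/s}(q^s)$ for some $s>1$.
\item[(ii)] $G=SU_N(q)$, $X=Sp_N(q)$, and $V=V_\theta$ with $\theta^2\neq1$.
\item[(iii)] $G$ is a spin group, $X$ is the stabilizer of a non-singular vector $z$, and $V=L(\sigma)$ for a $z$-admissible $\sigma$.
\end{enumerate}
Conversely, $\Res^G_XV$ is irreducible in {\rm (ii)} and {\rm (iii)}, and in {\rm (i)} if $X=Sp_{N/s}(q^s)$.
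\end{theorem}

The modules in (iii) are far from small. For example, if $q$ is odd, then $\Spin_{4k+1}(q)$ has complex representations of degree $\frac12\prod_{i=1}^k(q^{4i-2}-1)$ which are irreducible over $\Spin^-_{4k}(q)$.

As in \cite{Sa,KT,KST}, we produce $X$-endomorphisms of $V$ by mapping a permutation module into $\End(V)$. The new point is that our permutation modules carry a commuting action of the scalars, and this makes their submodule structure irrelevant. The outcome is a criterion, uniform in $\ell$, which is tested on the stabilizer of a single point or line. The analysis of characters of unipotent radicals follows \cite{LS,GMST,MM}, and the notion of rank is due to Howe; see \cite{GH}. The functor used in \S7 is a form of Fourier--Jacobi descent; compare \cite{LW}. The pairs in Theorem \ref{quasi}(ii),(iii) may be viewed as finite analogues of the shared nilpotent orbits of Brylinski and Kostant \cite{BK}.

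We fix notation in \S2 and prove the reduction theorem in \S3. It is applied in \S4 to eliminate most maximal subgroups. Weil modules are treated in \S5, and parabolic subgroups in \S6. Quadratic modules are classified in \S7. Theorem \ref{main} is proved in \S8, and Theorem \ref{quasi} in \S9.

\section{Preliminaries}
We assume that $q\geq11$ throughout, and that $N\geq70$ except in \S7. Let $K$ be the field over which $W$ is defined: $K=\F_{q^2}$ in the unitary case and $K=\F_q$ otherwise. Put
$$\bar\lambda:=\lambda^q,\qquad A:=\{\lambda\in K^\times\mid\lambda\bar\lambda=1\}.$$
The form on $W$ is $(\cdot,\cdot)$, and in the orthogonal case the quadratic form is $Q$. The Witt index is $n$, so $n\geq34$. \emph{Points} and \emph{lines} are totally singular subspaces of dimension $1$ and $2$. We identify $p$-subgroups of $\Omega(W)$ with their lifts to $\Spin(W)$. If $V$ is a non-trivial irreducible $\F G$-module, then only central elements of $G$ act on it as scalars.

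Let $E$ be totally singular. Its stabilizer is $P_E$, with unipotent radical $U_E$. The elements of $U_E$ acting trivially on $E^\perp$ form an abelian group $Z_E$. For $E=\la x\ra$ we write $U_x$ and $Z_x$. For $u\in x^\perp$, let $\rho(x,u)\in U_x$ act on $x^\perp$ by $v\mapsto v-(v,u)x$. This element is unique modulo $Z_x$. In the orthogonal case $Z_x=1$, and $\rho(x,u)=\rho(u,-x)$ if $u\neq 0$ is singular.

Fix a non-trivial character $\psi:K\to\F^\times$, trivial on $\F_q$ in the unitary case. We use the following standard $G$-equivariant identifications.
\begin{enumerate}
\item[(a)] The characters of $U_x/Z_x$ are $\rho(x,u)\mapsto\psi((u,w))$ with $w\in x^\perp/\la x\ra$. The corresponding eigenspace in an $\F G$-module $V$ is $V_{x,w}$, and $w$ is a \emph{weight} of $V$ at $x$ if $V_{x,w}\neq0$. We have $V_{\lambda x,\lambda w}=V_{x,w}$.
\item[(b)] The characters of $Z_E$ correspond to \emph{forms} $\beta$ on $E$, compatibly with restriction to subspaces. These are quadratic, hermitian or alternating according as $G$ is symplectic, unitary or orthogonal. Write $\beta(\cdot,\cdot)$ for the associated pairing. If $\beta$ vanishes on $\la x\ra$, then its value at $\rho(x,e)$ is $\psi(\beta(e,x))$ for $e\in E$.
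\item[(c)] The characters of $U_E/Z_E$ correspond to linear maps $\varphi:E\to E^\perp/E$. The value at $\rho(x,u)$ is $\psi((u,\varphi(x)))$ for $x\in E$ and $u\in E^\perp$. Hence the eigenspace $V_\varphi$ satisfies
\begin{equation}\label{phi}
V_\varphi\subseteq\bigoplus_{w\equiv\varphi(x)\ (\bmod E)}V_{x,w}\qquad(0\neq x\in E).
\end{equation}
\end{enumerate}
The radical $\rad\beta$ consists of the $x$ such that $\beta$ vanishes on $\la x\ra$ and $\beta(\cdot,x)=0$. Its codimension is the rank of $\beta$. The \emph{rank} of $V$ is the largest rank of a form occurring in $V$.

\begin{lemma}\label{rank}
Let $V$ be a non-trivial irreducible $\F G$-module which is not a Weil module. Then a non-degenerate form on a line occurs in $V$, and $\dim V\geq|K|^{N-4}$.
\end{lemma}

\begin{proof}
Suppose that $V$ has rank at most $1$. If $G$ is orthogonal, or symplectic with $q$ even, then the forms of rank at most $1$ generate a proper subgroup of the character group of $Z_E$, for $E$ a line. So a non-trivial $p$-element acts trivially on $V$, which is impossible. In the unitary case $V$ has no nonzero weight $w$, since $w$ would give a form of rank $2$ on any line $\la x,u\ra$ with $(u,w)\neq0$. Now we use two results of \cite[\S2]{GMST}. A non-trivial irreducible module of $Sp_N(q)$, with $N\geq4$ and $q>3$ odd, is a Weil module if it has rank at most $1$. A non-trivial irreducible module of $SU_N(q)$, with $N\geq4$, is a Weil module if it has no nonzero weight.

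So $V$ has rank at least $2$, and a non-degenerate form $\beta$ on a line $F$ occurs. The commutator pairing induced by $\beta$ on $U_F/Z_F$ is non-degenerate, and this group has order $|K|^{2(N-4)}$. The bound follows.
\end{proof}

\begin{lemma}\label{occur}
Let $V\neq0$ be an $\F G$-module.
\begin{enumerate}
\item[(i)] The zero form occurs on every totally singular subspace of dimension at most $8$.
\item[(ii)] $V$ has a singular (possibly zero) weight.
\item[(iii)] On every maximal totally singular subspace, some form $\beta$ with $\dim\rad\beta\geq3$ occurs.
\end{enumerate}
\end{lemma}

\begin{proof}
A form on an $n$-space vanishes on some $8$-space, and $G$ is transitive on totally singular $8$-spaces. This gives (i). So there are an $8$-space $E_0$ and a map $\varphi:E_0\to E_0^\perp/E_0$ with $V_\varphi\neq0$. Choose a $3$-space $R\leq E_0$ such that $\varphi(R)$ is totally singular. Then (ii) follows from \eqref{phi}.

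Let $E\geq E_0$ be maximal totally singular with $E/E_0\geq\varphi(R)$. As $n>11$, we can take $E$ in any prescribed $G$-orbit. The space $V_\varphi$ is fixed by $Z_x$ and by $\rho(x,e)$ for all $0\ne x\in R$ and $e\in E$. Hence some form on $E$ with $R$ in its radical occurs.
\end{proof}

\section{Main reduction theorem}
Let $X\leq G$, and let $F$ be a point or a line, with stabilizer $X_F$ in $X$. Put
$$\Delta:=A\cdot\{\det(g|_F)\mid g\in X_F\},\qquad m(X,F):=[\F_q^\times:\F_q^\times\cap\Delta].$$

\begin{theorem}\label{reduction}
Let $V$ be an $\F G$-module with $\dim V>1$ such that $\Res^G_XV$ is irreducible.
\begin{enumerate}
\item[(i)] If $G$ is symplectic or unitary, then $m(X,F)\leq2$ for every point $F$.
\item[(ii)] If $G$ is orthogonal and $V$ is not quadratic, then $m(X,F)\leq4$ for every point $F$.
\item[(iii)] If $V$ is not a Weil module, then $m(X,F)\leq4$ for every line $F$.
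\end{enumerate}
\end{theorem}

\begin{proof}
Let $r:=\dim F$. Let $\Omega$ be the set of nonzero tensors $\omega=v_1\wedge\dots\wedge v_r$ with $F_\omega:=\la v_1,\dots,v_r\ra$ totally singular, taken modulo $A$. The group $G$ is transitive on $\Omega$. The group $C:=K^\times/A$ acts freely on $\Omega$ and commutes with $G$. Write $[\lambda]$ for the action of $\lambda\in K^\times$ on $\F\Omega$.

\smallskip
\emph{Step 1: a $G$-homomorphism $\alpha:\F\Omega\to\End(V)$.} For a constant $\nu\neq0$, let $\alpha(\omega)$ be the projection of $V$ onto the following sum of eigenspaces:
\begin{itemize}
\item in (i), that of the form on $\la v_1\ra$ with value $\nu$ at $v_1$;
\item in (ii), the $V_{v_1,w}$ with $Q(w)=\nu$;
\item in (iii), those of the forms $\beta$ on $F_\omega$ with $\det(\beta(v_i,v_j))=\nu$.
\end{itemize}
We can choose $\nu$ so that $\alpha(\omega)\neq0$, using Lemma \ref{rank} in case (iii). For fixed $\omega$, the $\alpha(c\omega)$ with $c\in C$ are then nonzero orthogonal idempotents. By Lemma \ref{occur}(i),(ii), their sum is not $1$. Therefore
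\begin{equation}\label{indep}
\sum_{c\in C}b_c\,\alpha(c\omega)\text{ is a scalar only if all }b_c=0.
\end{equation}
Let $\mathcal K$ be the set of $h\in\F\Omega$ such that $\alpha([\lambda]h)$ is a scalar for all $\lambda\in K^\times$. This is a $G\times C$-submodule. By Schur's lemma it contains every $X$-fixed element of $\F\Omega$.

\smallskip
\emph{Step 2: an element of $\mathcal K$ supported on $F$.} Fix $\omega_0$ with $F_{\omega_0}=F$. Let $h\in\mathcal K$ be the average over $U_F$ of the sum of the $X$-orbit of $\omega_0$. Define the level of $\omega\in\Omega$ to be
$$\dim(F_\omega\cap F)-\dim\bigl(F_\omega/(F_\omega\cap F^\perp)\bigr),$$
and write $h=\sum_{j=-r}^rh_j$, where $h_j$ is supported on level $j$. Each $h_j$ is $U_F$-fixed. Level $r$ means that $F_\omega=F$, and $U_F$ fixes $F$ pointwise, so
$$h_r=\sum_{c\in\Delta/A}c\,\omega_0.$$

Write $W=(F\oplus F^*)\perp W'$ with $F^*$ totally singular. Let $\mu$ generate $\F_q^\times$. Put $\lambda:=\mu^2$ in case (ii), and $\lambda:=\mu$ otherwise. Then $G$ contains an element $t$ acting as $\lambda,1,\lambda^{-1}$ on $F,W',F^*$. Any two totally singular subspaces lie in a common apartment, and $U_F$ is transitive on the subspaces opposite to $F$. So each $U_F$-orbit on $\Omega$ contains an $\omega$ for which $F_\omega$ is the sum of its intersections with $F$, $W'$ and $F^*$. If this $\omega$ has level $j$, then $t\omega=\lambda^j\omega$. As $t$ normalizes $U_F$, we get $th_j=[\lambda]^jh_j$.

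Next choose $g\in G$ stabilizing $F$ and $F^*$, with $\det(g|_F)=\mu$. (In the orthogonal case, the spinor norm is adjusted on $W'$.) Each $U_F$-orbit of level $-r$ contains an $\omega$ with $F_\omega=F^*$. Hence $gh_{\pm r}=[\mu]^{\pm1}h_{\pm r}$. It follows that the operator
$$(g-[\mu]^{-1})\prod_{|j|<r}(t-[\lambda]^j)$$
kills $h_j$ for all $j<r$. Up to a power of $[\mu]$, it sends $h_r$ to $f([\mu])h_r$, where $f(T)$ is
$$(T-1)(T^2-1),\qquad (T^2-1)^2,\qquad (T-1)(T^2-1)^2(T^3-1)$$
in cases (i), (ii), (iii) respectively. Thus $f([\mu])h_r\in\mathcal K$, and so $f([\mu])h_r=0$ by \eqref{indep}.

\smallskip
\emph{Step 3.} Let $m:=m(X,F)$. The elements $[\mu]^ih_r$ with $0\leq i<m$ have disjoint supports, and $[\mu]^mh_r=h_r$. So $T^m-1$ divides $f$ in $\F[T]$. This proves (ii). It also proves (i), since there $f\neq T^3-1$.

In (iii) we have $f=(T-1)^4(T+1)^2(T^2+T+1)$. So $m\leq8$, and the $\ell'$-part of $m$ is at most $3$. If $m\geq5$, this leaves $(m,\ell)=(5,5),(7,7),(8,2),(6,3),(6,2)$. The first three fail because the root $1$ of $f$ has multiplicity $4$, $4$, $6$ respectively. The fourth fails because $-1$ is only a double root. The last fails because a primitive cube root of unity is a simple root.
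\end{proof}

Call a point $F$ \emph{rigid} for $X$ if $\lambda\bar\lambda=\pm1$ for all $\lambda\in\Delta$. Call a line $F$ \emph{rigid} if $\Delta=A$. As $q\geq11$, a rigid point has $m(X,F)\geq(q-1)/\gcd(4,q-1)\geq3$, and a rigid line has $m(X,F)\geq5$. So a rigid point excludes all modules $V$ if $G$ is symplectic or unitary, and a rigid line excludes all $V$ except Weil modules.

\section{Non-parabolic subgroups}
We go through the maximal subgroups of $G$, using their description in \cite[Chapters 3, 4]{KL}.

\begin{lemma}\label{small}
Let $M\in\CL_6\cup\CL_7\cup\SCL$ be maximal in $G$. Assume that $M$ does not arise from an alternating group on its fully deleted permutation module. Then every $\F G$-module $V$ with $\dim V>1$ is reducible over $M$.
\end{lemma}

\begin{proof}
Suppose not. Then $H:=M/Z(G)$ has order at least $(\dim V)^2$. We have $|H|\leq|K|^{3N/2}$. For $\CL_6$ and $\CL_7$ this follows from the order formulas. For $\SCL$ we use \cite[Theorem 1]{BW}: as $N\geq70$, either $|H|<q^N$ or $H$ appears in \cite[Table 2]{BW}, and all entries of that table with $N\geq70$ satisfy the bound. By Lemma \ref{rank}, $V$ is a Weil module. In particular $|H|\geq(q^{N/2}-1)^2/4>8^N$.

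This excludes $\CL_6$, where $|H|\leq N^{2\log_2N+3}$. It also excludes the members of $\SCL$ whose socle $S$ is not of Lie type in characteristic $p$. Indeed, $|H|<2^{180}$ if $S$ is sporadic or alternating of degree at most $23$. For alternating groups of degree $a\geq24$ we have $N\geq a(a-5)/4$, whence $|H|<2^N$. For the remaining $S$, the Landazuri--Seitz bounds \cite{LS} give $|H|<8^N$. See \cite[\S3]{BW} for these estimates.

The module $V$ lifts to characteristic $0$, and the lift is irreducible over $M$. So $\dim V$ divides $|M|$. Now $\dim V$ is $(q^{N/2}\pm1)/2$, or a multiple of $(q^i-(-1)^i)/(q+1)$ with $i\in\{N-1,N\}$. Write $|K|=p^g$. By Zsigmondy's theorem, $|H|$ has a prime divisor $r$ such that
\begin{equation}\label{ppd}
\text{the order of $p$ modulo $r$ is at least }g(N-1)/2.
\end{equation}
If $M\in\CL_7$ with $N=a^t$, then $r\leq t$ or this order is at most $ga$. Both are impossible.

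So $S$ is of Lie type over some field $\F_{p^e}$. By \cite[5.4.6, 5.4.7]{KL}, we have $N=N_1^d$ with $d\geq e/g$ and $N_1\geq a$, where $a$ is the least dimension of a non-trivial projective representation of $S$ in characteristic $p$. As $r>e$ and $r>3$, the prime $r$ divides $|S|$. Hence $r\mid p^{ei}-1$ for some $i\leq2a$, where also $i\leq30$ if $S$ is exceptional. By \eqref{ppd}, $2di\geq N-1$.

For $d\geq2$ this gives $4dN_1\geq N_1^d-1$, which fails when $N_1^d\geq70$. For $d=1$ it shows that $S$ is classical, $a\geq18$ and $N\leq4a+1$. By \cite[5.4.11]{KL}, $W$ is then the natural module of $S$ up to an automorphism. This is excluded by the definition of $\SCL$.
\end{proof}

\begin{proposition}\label{nonpar}
Let $M$ be a non-parabolic maximal subgroup of $G$, and let $\Res^G_MV$ be irreducible with $\dim V>1$. Then one of the following holds:
\begin{enumerate}
\item[(i)] $G$ is orthogonal, $M$ stabilizes a non-singular $1$-space, and $V$ is quadratic.
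\item[(ii)] $G$ is symplectic, $V$ is a Weil module, and $M$ is $Sp_{N/s}(q^s).s$ or the stabilizer of an orthogonal decomposition of $W$.
\item[(iii)] $G$ is unitary, $V$ is a Weil module, and $M=N_G(Sp_N(q))$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Theorem \ref{reduction} to each $M$ not covered by Lemma \ref{small}.

\smallskip
{\bf Case 1:} $G$ is orthogonal and $M$ stabilizes a non-singular $\la z\ra$. Then $gz=\pm z$ for $g\in M$. So $m(M,F)\geq5$ for any point $F\not\leq z^\perp$, and $V$ is quadratic.

\smallskip
{\bf Case 2:} $M$ permutes the summands of $W=W_1\perp\dots\perp W_t$, where $t\geq2$, and all $\dim W_i\geq2$ unless $G$ is unitary. In the unitary case take $v_1\in W_1$ and $v_2\in W_2$ of norms $1$ and $-1$. Then $\la v_1+v_2\ra$ is rigid. Otherwise let $F$ be the graph of an anti-isometry between non-degenerate $2$-spaces in $W_1$ and $W_2$. The form on $F$ pulled back from $W_1$ is preserved by $M_F$ up to sign. So $F$ is a rigid line.

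\smallskip
{\bf Case 3:} $M$ permutes the totally singular summands of $W=E\oplus E^*$. Take dual bases $(e_i)$ and $(f_i)$. On any totally singular $F$, the pairing $(u,v)\mapsto(u_E,v_{E^*})$ of components is preserved by $M_F$ up to sign. So in the symplectic and unitary cases a point $\la e_1+cf_1\ra$ with $c\neq0$ is rigid. In the orthogonal case the line $\la e_1+f_2,e_2-f_1\ra$ is rigid.

\smallskip
{\bf Case 4:} $M\in\CL_3$. The form on $W$ is the trace of a form $b$ over an extension of $K$ of prime degree $s$. Each $g\in M$ satisfies $b(gu,gv)=b(u,v)^\gamma$ for some $\gamma$ in the Galois group. Choose $0\neq c\in\F_{q^s}$ of trace zero such that $c^\gamma/c\in\F_q$ only if $c^\gamma/c=\pm1$. For $s=2$ any $c$ of trace zero will do. For $s\geq3$, a generator of the Galois group fixes at most $s$ one-dimensional subspaces of $\F_{q^s}$, while the kernel of the trace has more than $s$ of them.

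If $b$ is of unitary type and $G$ is not orthogonal, take $v$ with $b(v,v)=c$. Then $\la v\ra$ is a rigid point. In all other cases take $u,v$ singular over the extension field, with $b(u,v)=c$. On the line $F=\la u,v\ra_K$, the form $b/c$ is $K$-valued and non-degenerate, and $M_F$ preserves it up to sign. So $F$ is rigid.

\smallskip
{\bf Case 5:} $M\in\CL_4$. Here $W=W_1\otimes W_2$, and each $g\in M$ acts as $g_1\otimes g_2$, for similitudes $g_i$ whose multipliers satisfy $\mu_1\mu_2=1$. Define a sesquilinear map $T:W\times W\to\End(W_1)$ by
$$T(a\otimes b,a'\otimes b'):u\mapsto(b,b')(u,a')a.$$
Then $T(gv,gv')=g_1T(v,v')g_1^{-1}$, and $T(v,v')$ has trace $(v,v')$. Let $e,f\in W_1$ and $e',f'\in W_2$ be hyperbolic pairs.

If $G$ is symplectic or unitary, choose $c\neq0$ such that $v=e\otimes e'+cf\otimes f'$ is singular. Then $T(v,v)$ has exactly two nonzero eigenvalues, counted with multiplicity, and their sum is zero. So $\la v\ra$ is rigid.

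If $G$ is orthogonal, we may assume that $W_2$ has a second hyperbolic pair $e'',f''$ perpendicular to the first. When both factors are orthogonal, take a non-singular $u\in\la e,f\ra^\perp$ and put
$$v=e\otimes e'+u\otimes e'',\qquad v'=f\otimes f'-(u,u)^{-1}u\otimes f''.$$
The operator $T(v,v')-T(v',v)$ depends linearly on $v\wedge v'$, and its nonzero eigenvalues are $\pm1$. So the line $\la v,v'\ra$ is rigid. When both factors are symplectic, let
$$F=\la e\otimes e'+f\otimes e'',\ f\otimes f'+e\otimes f''\ra.$$
Contraction gives an equivariant isomorphism $F\otimes\la e,f\ra^*\to\la e',f',e'',f''\ra$. So $\det(g|_F)^2\mu_1^{-2}=\mu_2^2$ for $g\in M_F$, and $F$ is rigid.

\smallskip
{\bf Case 6:} $M$ normalizes a group of the same kind over a proper subfield $\F_{q_0}$. Its elements act as $cg_0$, where $g_0$ is a similitude defined over the subfield and $c\bar c\in\F_{q_0}$. Let $F$ be defined over the subfield. Put $a:=(q-1)/(q_0-1)$, so that $a\geq5$. If $F$ is a point, then $\lambda\bar\lambda\in\F_{q_0}$ for $\lambda\in\Delta$, whence $m(M,F)\geq a/2>2$. If $G$ is orthogonal and $F$ is a line, then $\Delta\leq\F_{q_0}^\times$, whence $m(M,F)\geq a$.

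\smallskip
{\bf Case 7:} $M$ preserves a second form up to scalars. If $G$ is symplectic and $M=O^\pm_N(q)$, any point which is non-singular for the quadratic form is rigid. Let $G$ be unitary and $M$ be of type $O_N(q)$ or $Sp_N(q)$. Let $B$ be the $K$-bilinear extension of the corresponding $\F_q$-form, with hyperbolic pairs $e_i,f_i$ over $\F_q$. Then $M$ multiplies $B$ by elements of $A$. For type $O_N(q)$, the point $\la e_1+cf_1\ra$ with $\bar c=-c\neq0$ is rigid, because $B$ is nonzero on it. For type $Sp_N(q)$, the line $\la e_1+ce_2,f_1-\bar c^{-1}f_2\ra$ with $c\notin\F_q$ is rigid for the same reason.

\smallskip
{\bf Case 8:} $G$ is orthogonal, $q$ is odd, and $M$ acts by signed permutations on $\F_q^a$. Here $W$ is either $\F_q^a$ or the fully deleted permutation module. Choose $b,c$ with $b^2+c^2=-3$. Let $u$ and $v$ have the entries
$$1,-1,1,-1,1,-1,b,-b,c,-c$$
on two disjoint sets of ten coordinates, and zeros elsewhere. They span a line $F$ of $W$. Since $a>40$, the group $M_F$ stabilizes $\la u,v\ra\leq\F_q^a$. It permutes the coordinate functionals on this space up to sign, preserving their multiplicities. The most frequent nonzero ones form the basis dual to $u,v$. So $F$ is rigid.
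\end{proof}

\section{Weil modules}
We refer to \cite{Ge,GMST} for the basic properties of Weil modules.

\begin{lemma}\label{weilsp}
In case {\rm (ii)} of Proposition \ref{nonpar}, the restriction is irreducible precisely in the cases listed in Theorem \ref{main}{\rm (i)}.
\end{lemma}

\begin{proof}
An irreducible Weil module restricts to an irreducible Weil module of $Sp_{N/s}(q^s)$. Now let $M$ stabilize $W=W_1\perp\dots\perp W_t$. The elements acting as $\pm1$ on each $W_i$ form a non-central normal $2$-subgroup $D$ of $M$, so $\ell\neq2$. The module $V$ is a sum of products $\omega_1^\pm\boxtimes\dots\boxtimes\omega_t^\pm$ of even and odd Weil modules, taken over all choices in which the number of odd factors has a fixed parity. These summands are the eigenspaces of $D$, and each is irreducible over $\prod_i Sp(W_i)$. They are permuted transitively exactly when $t=2$, the parity is odd, and $M$ interchanges $W_1$ and $W_2$.
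\end{proof}

Now let $G=SU_{2n}(q)$ and $X=Sp_{2n}(q)$. Let $E_0\oplus E_0^*$ be a decomposition of the natural module of $X$ into totally singular subspaces, and extend scalars to get $W=E\oplus E^*$. The Weil representation is realized on the $\F$-valued functions on $E^*$, with the Levi subgroup acting by substitution. For $\theta:A\to\F^\times$, put
$$V_\theta:=\{\phi\mid\phi(\zeta y)=\theta(\zeta)\phi(y)\text{ for all }\zeta\in A,\ y\in E^*\}.$$
The irreducible Weil modules are the $V_\theta$ with $\theta\neq1$ and the unique non-trivial composition factor of $V_1$.

\begin{lemma}\label{weilsu}
A Weil module is irreducible over $X$ if and only if it is $V_\theta$ with $\theta^2\neq1$. It is irreducible over $M=N_G(X)$ precisely in the cases listed in Theorem \ref{main}{\rm (ii)}.
\end{lemma}

\begin{proof}
The group $M$ is generated by $X$ and the Levi elements $d_\lambda$ which act as a scalar $\lambda$ on $E^*$, where $(\lambda/\bar\lambda)^n=1$. The operator $J$ induced by $y\mapsto\bar y$ normalizes $G$, induces a non-trivial automorphism of $G/Z(G)$, and commutes with $X$. If $\theta^2=1$, then $J$ preserves $V_\theta$, and there $Jd_\lambda=\theta(\lambda/\bar\lambda)d_\lambda J$. This proves all the assertions of reducibility.

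Let $\theta\neq1$. View $y\in E^*$ as an $\F_q$-linear map $E_0\to K$. On the delta function at $y$, the group $Z_{E_0}<X$ acts by a fixed multiple of the quadratic form $e\mapsto y(e)\overline{y(e)}$. Let $V'\leq V_\theta$ consist of the functions supported on maps of rank $2$. The forms occurring in $V'$ make up one $GL(E_0)$-orbit. The stabilizer of such a form acts on its eigenspace through $O_2^-(q)=A.2$, as the module induced from $\theta$. So $V'$ is irreducible over $P_{E_0}<X$ if $\theta^2\neq1$. If $\theta$ has order $2$, the two eigenspaces of $J$ on $V'$ are non-isomorphic irreducible $P_{E_0}$-modules. They are interchanged by $d_\lambda$ when $\theta(\lambda/\bar\lambda)=-1$.

Since $V_\theta^*\cong V_{\theta^{-1}}$, it remains to show that every nonzero $X$-submodule $Y\leq V_\theta$ meets $V'$. If not, $Y$ contains an eigenvector of $Z_{E_0}$ supported on a single orbit $Ay$, where $y\in Kf$ for some $0\neq f\in E_0^*$. Take $f'\in E_0^*$ independent of $f$. A transvection with center $f'$ acts as convolution along $Kf'$ with a Gaussian, which vanishes nowhere. The cosets $\zeta y+Kf'$ are distinct. So the image of our eigenvector is nonzero on all of $y+Kf'$, and this coset contains maps of rank $2$. As $Y$ is the sum of its $Z_{E_0}$-eigenspaces, it meets $V'$.
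\end{proof}

\section{Parabolic subgroups}

\begin{proposition}\label{parab}
Let $E\neq0$ be totally singular, with $\dim E\geq2$ if $G$ is orthogonal. Suppose that $\dim V>1$ and $V$ is irreducible over $P_E$. Then $\dim E=n$, and $V$ has rank at most $2$, $3$ or $4$, according as $G$ is symplectic, unitary or orthogonal.
\end{proposition}

\begin{proof}
By Clifford's theorem, all forms on $E$ which occur in $V$ have the same rank $k$. We have $k>0$, since $Z_E\neq1$.

1) Suppose that $\dim E<n$. By Lemma \ref{occur}(iii), a degenerate form $\beta$ occurs on a subspace $E'$ with $\dim E'=\dim E+1$. All hyperplanes of $E'$ are conjugate to $E$, so $\beta$ has rank $k$ on each of them. In particular $\beta\neq0$. But then $\beta$ has smaller rank on a hyperplane containing $\rad\beta$ than on one not containing it, a contradiction.

So $\dim E=n$, and $k\leq n-3$ by Lemma \ref{occur}(iii). Every totally singular $(k+2)$-space is conjugate to a subspace of $E$. Hence $V$ has rank $k$.

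2) We claim that $V$ has no nonzero singular weight. Otherwise we may assume that $V_{x,w}\neq0$, with $x,w\in E$ independent. The group $Z_E$ preserves $V_{x,w}$. Let $v\in V_{x,w}$ be an eigenvector, with form $\beta$. Then $x\in\rad\beta$. Since $\dim\rad\beta\geq2$, there is a complement $E_1$ to $\rad\beta$ in $E$ with $w\notin E_1+\la x\ra$. Choose a singular $u$ perpendicular to $E_1+\la x\ra$ with $(u,w)\neq0$, and put $E_2:=E_1\oplus\la x,u\ra$.

The vector $v$ is a common eigenvector of $Z_{E_1}$ and $U_x\cap Z_{E_2}$. So some form $\beta'$ on $E_2$ occurs which agrees with $\beta$ on $E_1$, vanishes on $\la x\ra$, and satisfies $\beta'(e,x)=(e,w)$ for $e\in E_2$. This form has rank $k+2$, a contradiction.

3) Let $d=1,2,3$ in the symplectic, unitary and orthogonal cases respectively. Suppose that $k$ exceeds the stated bound, so that $k\geq3,4,6$ respectively. Then a form $\beta$ occurring on $E$ vanishes on a $d$-space $E_0$ with $E_0\cap\rad\beta=0$. Hence $V_\varphi\neq0$ for some $\varphi:E_0\to E_0^\perp/E_0$ with $(e,\varphi(x))=\beta(e,x)$ for all $e\in E$ and $x\in E_0$. This $\varphi$ is injective, so its image contains a nonzero singular vector. By \eqref{phi}, this contradicts 2).
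\end{proof}

\begin{remark}\label{sharp}
The bounds are attained. Let $\ell=0$, $q$ be odd and $N=2n$. Let $H$ be $O_2^-(q)$, $GU_3(q)$ or $Sp_4(q)$ respectively, acting on $K^k$. Let $\pi$ be the determinant character in the first case, and the cuspidal unipotent representation in the other two. The Weil representation of the dual pair $(G,H)$ makes the $H$-equivariant functions $\Hom(E,K^k)\to\pi$ into a $G$-module. The pointwise stabilizer of a hyperplane of $K^k$ fixes no nonzero vector of $\pi$. So these functions are supported on surjective maps, and $P_E$ acts irreducibly on them.
\end{remark}

\section{Quadratic modules}
In this section $G=\Spin(W)$, and we only assume that $N\geq6$. A \emph{flag} is a pair of nonzero singular vectors $x\in W$ and $w\in x^\perp/\la x\ra$. Fix a flag $(x,w)$ and lift $w$ to $W$. Let $W''$ be the orthogonal complement of a non-degenerate $4$-space containing $x$ and $w$, and put $G'':=\Spin(W'')$. Since $O(W'')$ maps onto $O(W)/\Omega(W)$, Witt's lemma shows that $G$ is transitive on flags. The stabilizer of $(x,w)$ is $U_x\,\rho(w,W'')\,G''$. Define an exact functor from $\F G$-modules to $\F G''$-modules by
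$$DV:=V_{x,w}.$$

\begin{lemma}\label{local}
Let $V$ be a quadratic $\F G$-module.
\begin{enumerate}
\item[(i)] The group $\rho(w,W'')$ acts trivially on $DV$, and $DV$ is a quadratic $\F G''$-module.
\item[(ii)] If $F$ is a line, then every $U_F$-submodule of $[V,Z_F]$ is stable under $U_y$ for all $0\neq y\in F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{phi}, if $V_\varphi\neq0$ then $\varphi$ has totally singular image. Apply this to the line $\la x,w\ra$. We see that the characters of $\rho(w,W'')$ on $DV$ are given by singular vectors of $W''$. So it suffices to show that $\rho(w,u)$ acts trivially for singular $0\neq u\in W''$. Consider the line $\la x,u\ra$. The space $DV$ lies in the sum of the $V_\varphi$ for this line with $\varphi(x)=w$. On each of these, $\rho(w,u)=\rho(u,-w)$ acts as $\psi(-(\varphi(x),\varphi(u)))=1$.

Thus $DV$ is fixed by $\rho(u,\la x,w\ra)$. So a weight of $DV$ at $u$ is congruent modulo $\la x,w\ra$ to a weight of $V$ at $u$, and hence is singular.

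(ii) Let $F=\la y,y'\ra$. Then $[V,Z_F]$ is the sum of the $V_{y,v}$ with $(y',v)\neq0$. Two vectors $v$ give the same character of $U_y\cap U_F$ only if they differ by a multiple of $y'$. Moreover, $Q(v+cy')$ vanishes for only one $c$. So these $V_{y,v}$ are the eigenspaces of $U_y\cap U_F$. Every $U_F$-submodule is the sum of its intersections with them, and so is $U_y$-stable.
\end{proof}

\begin{proposition}\label{descent}
Let $V$ be a quadratic $\F G$-module and $Y$ be a $G''$-submodule of $DV$. Then the $G$-submodule $\tilde Y$ generated by $Y$ satisfies $D\tilde Y=Y$. Consequently, if $V$ is irreducible and non-trivial, then $DV$ is irreducible, and $DV$ determines $V$ among the irreducible quadratic modules.
\end{proposition}

\begin{proof}
By Lemma \ref{local}(i), $Y$ is stable under the stabilizer of $(x,w)$. So we obtain a $G$-equivariant family of subspaces $Y_{y,v}\leq V_{y,v}$, indexed by the flags, with $Y_{x,w}=Y$. Put $Y[y]:=\bigoplus_vY_{y,v}$.

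Let $F$ be a line and $0\ne y\in F$. The projection of $Y[y]$ to $[V,Z_F]$ is the sum of the $Y_{y,v}$ with $v\notin F^\perp$. It is $U_F$-stable, because $U_F$ fixes $y$. By Lemma \ref{local}(ii), it is stable under a subgroup of $P_F$ which is transitive on $F\setminus\{0\}$. So it does not depend on $y$.

Let $\pi_{y,v}$ be the projection of $V$ onto $V_{y,v}$. We have shown that, for singular $z\in y^\perp$ with $(z,v)\neq0$,
\begin{equation}\label{move}
Y_{y,v}\subseteq Y[z]\qquad\text{and}\qquad\pi_{y,v}Y[z]\subseteq Y_{y,v}.
\end{equation}

As $\tilde Y=\sum Y_{y,v}$, we must prove that $\pi_{x,w}Y_{y,v}\subseteq Y$ for every flag $(y,v)$. We use the fact that two hyperplanes cannot cover the singular vectors of a non-degenerate space of dimension at least $4$. If $(x,y)\neq0$ or $y\in\la x\ra$, choose a singular $z\in\la x,y\ra^\perp$ with $(z,v)\neq0\neq(z,w)$. Then \eqref{move} gives
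$$\pi_{x,w}Y_{y,v}\subseteq\pi_{x,w}Y[z]\subseteq Y.$$
In the remaining case choose a singular $z\in y^\perp$ with $(z,v)\neq0\neq(z,x)$. Then $Y_{y,v}\subseteq Y[z]$, and the first case applies to each summand of $Y[z]$.

If $V$ is irreducible and non-trivial, then $U_x$ acts non-trivially. So $DV\neq0$, and $DV$ is irreducible by what we have proved. Finally let $DV\cong DV'$, with $V'$ irreducible and quadratic. The graph of an isomorphism generates a proper nonzero submodule of $V\oplus V'$ different from both summands. Hence $V\cong V'$.
\end{proof}

Let $k$ and $W_0$ be as in the Introduction. We call the $\F\Spin(W_0)$-module $D^kV$ the \emph{core} of $V$.

\begin{theorem}\label{class}
For each $\sigma\in\Sigma$ there is a unique irreducible quadratic $\F G$-module $L(\sigma)$ with core $\sigma$. For any other irreducible quadratic module $V$, there is $j\leq k$ such that $D^jV$ is the trivial one-dimensional module, and $j$ determines $V$.
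\end{theorem}

\begin{proof}
1) The set $\Sigma$ consists of the non-trivial irreducible quadratic modules of $\Spin(W_0)$. Indeed, in dimension $2$ every module is quadratic. In dimension $3$, and in dimension $4$ of minus type, there are no nonzero singular weights. For $SL_2(q)\times SL_2(q)$, the singular weights are the characters which are trivial on one of the two root subgroups. For $Sp_4(q)$, they are the forms of rank at most $1$, and the result of \cite{GMST} quoted in Lemma \ref{rank} applies. By Proposition \ref{descent}, only the existence of $L(\sigma)$ remains to be proved.

Reduction modulo $\ell$ preserves the property of being quadratic, and it commutes with $D$ on Grothendieck groups. Each $\sigma\in\Sigma$ is a composition factor of the reduction of a member of the corresponding set in characteristic $0$. So we may assume that $\ell=0$. It suffices to find a quadratic module whose core contains $\sigma$.

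\smallskip
2) Let $N$ be even and $\epsilon=+$. Let $E$ be maximal totally singular. The action on a highest weight vector of a half-spin module gives a homomorphism $P_E\to K^\times$. Inflate a character $\chi$ of $K^\times$ along it, and let $V=\Ind_{P_E}^G\chi$.

Let $x,y$ be a hyperbolic pair. The conjugates of $E$ which contain $x$ are fixed by $U_x$. The other $U_x$-orbits are represented by subspaces $\la y\ra\oplus E'$ with $E'\leq\la x,y\ra^\perp$, and the stabilizer of such a subspace in $U_x$ is $\rho(x,E')$. This orbit contributes each vector of $E'$ once as a weight. So $V$ is quadratic, and $DV$ is the analogous induced module for $G''$. Letting $E$ and $\chi$ vary, we obtain as cores all characters of $\Spin_2^+(q)$, and all $\tau\boxtimes1$ and $1\boxtimes\tau$ with $\tau$ induced from a linear character of a Borel subgroup.

\smallskip
3) For a semisimple element $s$ of the dual group $G^*$, let $\chi_s$ be the restriction to $G$ of the semisimple character attached to a lift of $s$ in a regular embedding. Its degree is the $p'$-part of the index in $G^*$ of the connected centralizer of $s$. For groups with connected center, the Harish-Chandra restriction of a semisimple character to a Levi subgroup $L$ is the sum of the semisimple characters of $L$ whose parameters are conjugate to the given one. This follows from the restriction formula for Gelfand--Graev characters and duality \cite[Chapters 8, 14]{DM}. Consider the following elements $s$, where the brackets are Gaussian binomial coefficients in $q^2$:
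$$
\begin{array}{c|l|l|l}
 & N & \text{type of centralizer} & d_N:=\chi_s(1)\\ \hline
\text{(a)} & 2m,\ \epsilon=(-)^m & GU_m(q) & \prod_{i=1}^{m-1}(q^i+(-1)^i)\\
\text{(b)} & 4k+1 & Sp_{2k}(q^2) & \prod_{i=1}^k(q^{4i-2}-1)\\
\text{(c)} & 4k+1 & Sp_{2k}(q)\times Sp_{2k}(q) & \gb{2k}{k}
\end{array}
$$
In (a), $s$ is any non-trivial element of the central torus, which has order $q+1$. In (b) and (c), $s$ is an involution.

In each case $s$ is conjugate into the dual of a Levi subgroup of $P_{\la x,w\ra}$, with a regular $GL_2$-component and with second component $s''$ of the same kind in dimension $N-4$. So the fixed space of $U_{\la x,w\ra}$ contains the $SL_2(q)\times G''$-module $\tau\boxtimes\chi_{s''}$, where $\tau$ is a Deligne--Lusztig character of degree $q\pm1$. As $\tau$ contains every non-trivial character of a root subgroup, $D\chi_s$ contains $\chi_{s''}$.

Let $\nu$ be the number of nonzero singular vectors in $x^\perp/\la x\ra$. Then $\nu=(q^{m-1}-\epsilon)(q^{m-2}+\epsilon)$ in (a), and $\nu=q^{4k-2}-1$ otherwise. In (a) and (b) we have $d_N=\nu d_{N-4}$. In (c), a lift of $s$ is conjugate in two ways into the Levi subgroup of type $GL_1\times Sp_{4k-2}$. So the zero weight has multiplicity at least $2\gb{2k-1}{k}$, while
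$$\gb{2k}{k}=2\gb{2k-1}{k}+\nu\gb{2k-2}{k-1}.$$
In every case the weights we have found account for the whole degree. Hence $\chi_s$ is quadratic and $D\chi_s=\chi_{s''}$.

From (a) we obtain as cores all non-trivial characters of $\Spin_2^-(q)$. We also obtain, on either factor of $\Spin_4^+(q)$, all Deligne--Lusztig characters of degree $q-1$ attached to non-trivial characters of the non-split torus. The cores in (b) and (c) are quadratic of degree $q^2\mp1$, are stable under diagonal automorphisms, and have no trivial constituent. So together they contain all four Weil characters. With 2), this covers $\Sigma$.
\end{proof}

The proof shows that the composition factors of the reductions of the characters (a) and (b) satisfy the condition of Theorem \ref{main}(iv). It also shows that the character (b) is the sum of two conjugate irreducible characters, which gives the example in the Introduction.

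\section{Stabilizers of one-dimensional subspaces}
Let $G=\Spin(W)$ and let $z\in W$ be non-singular. Let $X$ and $M$ be the stabilizers of $z$ and $\la z\ra$. Thus $X$ is a spin group of dimension $N-1$ if $q$ is odd, and $X=M\cong Sp_{N-2}(q)$ if $q$ is even. We regard $G$ as a subgroup of the Clifford algebra, so that $-1$ generates the kernel of $G\to\Omega(W)$. Conjugation by $z$ defines an automorphism $\gamma$ of $G$. It fixes $X$ pointwise and multiplies the elements of $M\setminus X$ by $-1$.

\begin{theorem}\label{hyper}
Let $V$ be a non-trivial irreducible quadratic $\F G$-module.
\begin{enumerate}
\item[(i)] $\Res^G_XV$ is irreducible if and only if $V^\gamma\not\cong V$.
\item[(ii)] $\Res^G_MV$ is irreducible if and only if $V^\gamma\not\cong V$ or $-1$ acts non-trivially on $V$.
\item[(iii)] $V^\gamma\not\cong V$ if and only if $V=L(\sigma)$ for a $z$-admissible $\sigma$.
\end{enumerate}
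\end{theorem}

\begin{proof}
An isomorphism $V\to V^\gamma$ is a non-scalar operator commuting with $X$. It commutes with $M$ if $-1$ acts trivially. So the conditions in (i) and (ii) are necessary. For sufficiency, put $H:=X$ if $V^\gamma\not\cong V$. Otherwise assume that $-1$ acts non-trivially, and put $H:=M$.

Fix a singular $0\neq x\in z^\perp$, and let $R:=\rho(x,\la z\ra)$. The eigenspaces of $U_x\cap X$ are the sums of the $V_{x,w}$ over the cosets $w+\la z\ra$. Let $w$ be singular. If $(w,z)=0$, then $w$ is the only singular vector in its coset. Otherwise there is exactly one more, namely the image $w'$ of $w$ under the reflection in $z$. So in the decomposition
$$V=V^R\oplus V',\qquad V':=\bigoplus_{(w,z)\neq0}V_{x,w},$$
the two summands have no character of $U_x\cap X$ in common.

\smallskip
\emph{Step 1: $V'$ is irreducible over $H\cap P_{\la x\ra}$.} Take a hyperbolic pair $x,y\in z^\perp$ and a singular $w\in\la x,y\ra^\perp$ with $(w,z)\neq0$. Define $D$ using $W''=\la x,y,w,z\ra^\perp$, so that $G''\leq X$. By Witt's lemma, with an adjustment on $W''$, the group $X\cap P_{\la x\ra}$ is transitive on the nonzero summands of $V'$. By Proposition \ref{descent}, $V_{x,w}$ and $V_{x,w'}$ are irreducible over $G''$. So it suffices to show that they are non-isomorphic as modules for their common stabilizer in $H\cap P_{\la x\ra}$.

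Choose $v\in W''$ with $Q(v)Q(z)=1$, and put $g:=zv\in G$. Then $V_{x,w'}=gV_{x,w}$, and $g$ acts on $G''$ as conjugation by $v$. Hence $V_{x,w'}\cong D(V^\gamma)$. If $V^\gamma\not\cong V$, we are done by Proposition \ref{descent}.

Otherwise let $h\in\Spin(\la x,y,w,z\ra)$ act as $-1$ on this $4$-space. Then $h\in M$, $h$ centralizes $G''$, and $h$ preserves $V_{x,w}$ and $V_{x,w'}$. So it acts as a scalar on each. Since $ghg^{-1}=-h$, the two scalars differ.

\smallskip
\emph{Step 2.} Suppose that $Y$ is a proper nonzero $H$-submodule of $V$. By Step 1, either $Y\leq V^R$ or $V'\leq Y$. In the second case we replace $Y$ by its annihilator in the quadratic module $V^*$. So we may assume that $R$, and hence every $X$-conjugate of $R$, acts trivially on $Y$.

These conjugates generate a group containing the quasi-simple group $X$. Indeed, $R\leq X$ if $q$ is even. If $q$ is odd and $\la x,x'\ra$ is a line in $z^\perp$, then $[\rho(x,z),\rho(x',z)]$ is a non-trivial $p$-element of $X$. So $X$ acts trivially on $Y$. The fixed space of $U_x\cap X$ is $V_{x,0}$, so $U_x$ acts trivially on $Y$, and so does its $X$-conjugate $U_y$. These two groups generate $G$, a contradiction.

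\smallskip
For (iii) we may assume that $z\in W_0$. Then twisting by $\gamma$ commutes with $D$. By Theorem \ref{class}, $V^\gamma\not\cong V$ if and only if $V=L(\sigma)$ with $\sigma^\gamma\not\cong\sigma$. Now $\gamma$ inverts $\Spin_2^\epsilon(q)$, and it interchanges the factors of $\Spin_4^+(q)$. On $\Spin_5(q)$ it is induced by the element of $SO(W_0)$ which is $-1$ on the $4$-space $z^\perp\cap W_0$. So it is inner if $z^\perp$ has plus type. Otherwise it is an outer diagonal automorphism, and such an automorphism fixes no Weil module.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For non-parabolic $M$, combine Proposition \ref{nonpar} with Lemmas \ref{weilsp} and \ref{weilsu} and Theorem \ref{hyper}. Note that $-1$ acts by the same scalar on $V$ and on each nonzero $D^jV$. So it acts non-trivially exactly when $V=L(\sigma)$ and $\sigma$ does not factor through $\Omega(W_0)$.

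Proposition \ref{parab} deals with all parabolic subgroups except $M=P_{\la x\ra}$ in a spin group. If $V$ is irreducible over this group, its weights form a single orbit, which is not $\{0\}$. By Lemma \ref{occur}(ii) they are singular, so (iv) holds. Conversely, in case (iv) the group $M$ is transitive on the weight spaces, and $DV$ is irreducible by Proposition \ref{descent}. So $\Res^G_MV$ is irreducible.
\end{proof}

\section{Quasi-simple subgroups}

\begin{lemma}\label{nopar}
Let $X\leq G$ be quasi-simple, and let $\Res^G_XV$ be irreducible with $\dim V>1$. Then $X$ lies in no proper parabolic subgroup of $G$.
\end{lemma}

\begin{proof}
By Schur's lemma, every proper normal subgroup of $X$ lies in $Z(G)$. By Theorem \ref{main}, there are two cases to exclude.

\smallskip
{\bf Case 1:} $G$ is orthogonal and $X\leq P_{\la x\ra}$. Then $X$ fixes $x$. Its image $\bar X$ in $\Omega(W')$, where $W'=x^\perp/\la x\ra$, is transitive on the weights, and hence on the singular points. By the classification of maximal factorizations \cite[Theorem A]{LPS}, applied to $\Omega(W')$ and then to its unitary subgroup, $\bar X$ is $\Omega(W')$ or $SU_{(N-2)/2}(q)$. In both cases $H^1(\bar X,W')=0$ by \cite{JP}. As $X\cap U_x=1$, it follows that $X$ fixes a hyperbolic pair $x,y$. So $X$ is centralized by a non-central element of $G$, a contradiction.

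\smallskip
{\bf Case 2:} $X\leq P_E$ with $\dim E=n$. The image $\bar X$ of $X$ in $GL(W)$ acts faithfully on $E$. It is transitive on the forms occurring on $E$. So it is transitive on their radicals, which are all the subspaces of some codimension $k$ with $1\leq k\leq4$. Hence it is also transitive on the subspaces of each smaller codimension.

By Hering's theorem \cite[Proposition 3.3]{KT}, $\bar X$ is $SL_a(K_1)$, $Sp_a(K_1)$ or $G_2(K_1)$ on its natural module, for a field $K_1\supseteq K$. Here $a>2$, because $\dim V\geq(|E|-1)/(|K|-1)>|E|^{1/2}+1$. If $G$ is orthogonal then $k\geq2$, and transitivity on subspaces of codimension $2$ forces $\bar X=SL(E)$.

Let $r=2$ if $G$ is orthogonal, and $r=1$ otherwise. Take $E_0\leq E$ of codimension $r$, and put $E_1:=E/E_0$. For each of the groups above, the stabilizer of $E_0$ induces $GL(E_1)$ on $E_1$, with a perfect kernel. This kernel acts on $E_0^\perp/E_0$ through a solvable group, and so acts trivially. Thus the stabilizer acts on $E_0^\perp/E_0$ through $GL(E_1)$.

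The center of $GL(E_1)$ acts on $E_1$, $E^\perp/E$ and $E_0^\perp/E^\perp$ by the distinct characters $\lambda$, $1$ and $\bar\lambda^{-1}$. Its last eigenspace is an invariant totally singular subspace $E_1^*$ opposite to $E_1$. Choose $F_1\leq E_1\oplus E_1^*$ as in Case 3 of Proposition \ref{nonpar}, and lift it to a totally singular $r$-space $F\leq E_0^\perp$. The group $X_F$ stabilizes $E\cap F^\perp=E_0$, and hence $F_1$. So $F$ is rigid for $X$, contrary to Theorem \ref{reduction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quasi}]
The converse statements were proved in Lemmas \ref{weilsp} and \ref{weilsu} and Theorem \ref{hyper}. Let $\Res^G_XV$ be irreducible, and let $M\geq X$ be a maximal subgroup of $G$. By Lemma \ref{nopar}, $M$ is as in (i), (ii) or (iii) of Theorem \ref{main}. Moreover, $X$ lies in the last term $X_1$ of the derived series of $M$, so $V$ is irreducible over $X_1$. This rules out the wreath product, whose base group is reducible on $V$. The field extension subgroups give conclusion (i).

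If $G$ is unitary, then $X_1=Sp_N(q)$ and $\theta^2\neq1$ by Lemma \ref{weilsu}, and $V$ has rank $2$ as an $X_1$-module. If $G$ is orthogonal, then $X_1$ is the stabilizer of $z$, and $V=L(\sigma)$ for a $z$-admissible $\sigma$ by Theorem \ref{hyper}. For even $q$ we have $X_1=Sp_{N-2}(q)$. For odd $q$ the $X_1$-module $V$ is not quadratic, since a singular weight $w$ with $(w,z)\neq0$ has non-singular projection to $z^\perp$.

In each of these cases Theorem \ref{main} applies to $X_1$, as $N-2\geq70$. It shows that a maximal subgroup of $X_1$ which is irreducible on $V$ must be parabolic. Lemma \ref{nopar}, applied to $X_1$, now gives $X=X_1$.
\end{proof}

\end{document}
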